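\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\so}{\mathfrak{so}(5)}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\rg}{\operatorname{rg}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Self--similar blowup in energy supercritical Yang--Mills theory without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $SO(5)$ Yang--Mills equations in $1+5$ dimensions without symmetry assumptions.
Bizo\'n's self--similar solution $W_0$ is known to be stable under equivariant perturbations.
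We extend this stability theorem to a manifold of finite codimension in the space of all data,
and we prove that it cannot be extended to an open set.
The linearization at $W_0$ has a real eigenvalue in $(0.07,1)$, of multiplicity at least ten,
which comes neither from a symmetry nor from the gauge freedom.
We deduce that the smooth data, of any size, which blow up with profile $W_0$ up to Poincar\'e
and gauge transformations form a meagre set. The proofs use no numerical input.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is singularity formation for the Yang--Mills equations
\begin{equation}\label{eq:YM}
D^\alpha F_{\alpha\beta}=0,\qquad
F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta],\qquad
D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,],
\end{equation}
where $A$ is an $\so$--valued one--form on Minkowski space $\R^{1+5}$ with signature $(-,+,\dots,+)$.
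Eq.~\eqref{eq:YM} is invariant under the Poincar\'e group, under the gauge transformations
$g\cdot A=gAg^{-1}-dg\,g^{-1}$ with $SO(5)$--valued $g$, and under the scaling
$A\mapsto \ell^{-1}A(\cdot/\ell)$. The scaling multiplies the conserved energy by $\ell$, so the problem is
energy supercritical. For comparison, solutions in three space dimensions are global \cite{EM82}, and in
the critical dimension four they can blow up by concentrating an instanton \cite{KST09,RR12}.

Write $r=|x|$, $n=x/r$ and $x\wedge y=xy^T-yx^T$. The equivariant ansatz $A=(1-W(t,r))\,n\wedge dn$
reduces Eq.~\eqref{eq:YM} to
\begin{equation}\label{eq:W}
W_{tt}-W_{rr}-\tfrac2rW_r+\tfrac{3}{r^2}W(W^2-1)=0 .
\end{equation}
Cazenave, Shatah and Tahvildar-Zadeh \cite{CST98} constructed self--similar solutions of this equation,
and Bizo\'n \cite{B02} found the explicit one $W=W_0(\frac{r}{-t})$, where
\[
W_0(\rho)=\frac{1-\rho^2}{1+\frac35\rho^2},\qquad\text{that is,}\qquad
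A^*=\frac{8\,x\wedge dx}{5t^2+3|x|^2}.
\]
On the basis of equivariant simulations, $W_0$ is conjectured to be the profile of generic equivariant
blowup \cite{BT01,BC05,BB15}. Donninger \cite{D14} proved that an open set of equivariant data blows up
with this profile, provided $W_0$ is mode stable. Costin, Donninger, Glogi\'c and Huang \cite{CDGH16}
verified that hypothesis. The theorem has since been extended to higher dimensions and to the whole space
by Glogi\'c \cite{G22,G23}, and past the blowup time by Donninger and Ostermann \cite{DO23,DO24}.
All of these results assume equivariance.

Two recent developments suggest that this assumption could be removed. Donninger and Moscatelli \cite{DM26b},
building on \cite{WKD25,DM26a}, proved that the analogous self--similar wave map is stable without
symmetry. Greilhuber and Wallauch \cite{GW26} proved mode stability without symmetry for the analogous
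solution of the Yang--Mills heat flow in five dimensions. We show that Eq.~\eqref{eq:YM} behaves differently.

\begin{theorem}[main result, qualitative version]\label{thm:qual}
Consider Eq.~\eqref{eq:YM} without symmetry assumptions. The initial data which blow up with profile $W_0$
contain a manifold of finite codimension. This manifold passes through the data of Bizo\'n's solution and
includes all nearby equivariant data. However, the set of all smooth data which blow up with profile $W_0$ is
meagre. In particular, it has no interior points.
\end{theorem}

\subsection{The mode stability problem}
The linearization of Eq.~\eqref{eq:YM} at $A^*$ is
\begin{equation}\label{eq:lin}
D^\alpha \dot F_{\alpha\beta}+[B^\alpha,F_{\alpha\beta}]=0,\qquad
\dot F_{\alpha\beta}:=D_\alpha B_\beta-D_\beta B_\alpha,
\end{equation}
where $D$ and $F$ belong to $A^*$. A \emph{mode solution} with \emph{eigenvalue} $\lambda$ is a solution $B$
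of Eq.~\eqref{eq:lin} which is smooth on the cone $\mc C:=\{t<0,\ r\le -t\}$, boundary included, and whose
Cartesian components are homogeneous of degree $-1-\lambda$. Relative to $A^*$ it has size
$(-t)^{-\lambda}$. It is \emph{pure gauge} if $B=D\chi$ for some $\chi$. Translations produce mode
solutions with $\lambda=1$, and Lorentz transformations produce mode solutions with $\lambda=0$.

For equivariant modes $B=-(-t)^{-\lambda}u(\rho)\,n\wedge dn$, $\rho=\frac{r}{-t}$, Eq.~\eqref{eq:lin} becomes
\begin{equation}\label{eq:eqmode}
-(1-\rho^2)\big(u''+\tfrac2\rho u'\big)+2\lambda\rho u'+\lambda(\lambda+1)u+\tfrac{3}{\rho^2}(3W_0^2-1)u=0 .
\end{equation}
The main theorem of \cite{CDGH16} states that a nonzero solution $u\in C^\infty[0,1]$ of
Eq.~\eqref{eq:eqmode} with $\Re\lambda\ge0$ has $\lambda=1$ and is a multiple of $u_1:=\rho W_0'$.
Outside the equivariant class there are genuine instabilities.

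\begin{theorem}[failure of mode stability]\label{thm:mode}
There exist a real number $\lambda_*$ with
\[ 0.07<\tfrac12(\sqrt{51}-7)<\lambda_*<1 \]
and a linear map $\Omega\mapsto B_\Omega$ from $\so$ to the mode solutions with eigenvalue $\lambda_*$
such that $B_\Omega$ is not pure gauge for any $\Omega\neq0$.
\end{theorem}

These modes carry a radial electric field, which vanishes identically under the equivariant ansatz.
Equivariant simulations therefore cannot detect them.

\subsection{The main result}
We use the temporal gauge $A_0=0$ and write $E=\partial_tA$. Let $\B_\ell(X)\subset\R^5$ be the closed ball
of radius $\ell$ about $X$, and put $\B_\ell=\B_\ell(0)$, $\B=\B_1$. Initial data are pairs $\mb d=(A,E)$
which satisfy the Gauss constraint $D_jE_j=0$. For a closed ball $\Sigma$ we denote by $\mc D(\Sigma)$ the
set of smooth data on $\Sigma$ with the $C^\infty$ topology. It is a closed subset of a Fr\'echet space
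and hence a Baire space. We rescale data to the unit ball by
\[ \mb U(\mb d;\ell,X)(\xi):=(\ell A_j,\ \ell^2E_j,\ \ell^2F_{ij})(X+\ell\xi),\qquad \xi\in\B. \]
Gauge transformations act on the first entry of such a triple as on a connection, and on the other two
by conjugation. If $\mb d(t)$ is a solution on
$\mc C_{T,X}:=\{0\le t<T,\ |x-X|\le T-t\}$, we set
\[ \Psi_{T,X}(\tau):=\mb U(\mb d(t);T-t,X),\qquad \tau=\log\tfrac{T}{T-t}. \]
For $v\in\R^5$ with $|v|<1$, the Lorentz boost of $A^*$ with velocity $v$ has a self--similar temporal
gauge, see Section~\ref{sec:boost}. We denote its data at $t=-1$, viewed as a triple on $\B$, by $\Psi^v$.
Spatial rotations and reflections act on $A^*$ as constant gauge transformations. Thus the next
definition allows for all symmetries which preserve the direction of time.

\begin{definition}\label{def:blow}
Data $\mb d\in\mc D(\B_2)$ \emph{blow up with profile $W_0$} if there are $T>0$ and $X$ with $T+|X|<2$,
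a velocity $v$, and smooth maps $g_\tau:\B\to SO(5)$ such that the solution is smooth on $\mc C_{T,X}$ and
$g_\tau\cdot\Psi_{T,X}(\tau)\to\Psi^v$ uniformly on $\B$ as $\tau\to\infty$.
\end{definition}

Let $\mb d^*$ be the data of $A^*(t-1,x)$ at $t=0$. Let $\mc D^k$ be the set of data in
$H^{k+2}\times H^{k+1}(\B_2)$, and write $\|\cdot\|_*$ for the norm of this Hilbert space.

\begin{theorem}[stability in finite codimension]\label{thm:stable}
For every sufficiently large $k$ there are $\omega>0$, an integer $N\ge15$, a neighborhood
$\mc U$ of $\mb d^*$ in $\mc D^k$ which is a Hilbert manifold, and a $C^1$ submanifold $\mc M\subset\mc U$ of
codimension $N$ with the following properties.
\begin{enumerate}
\item For each $\mb d\in\mc M$ there are $T,X,v$ and a constant $g\in SO(5)$ with
$|T-1|+|X|+|v|+|g-1|\lesssim\|\mb d-\mb d^*\|_*$ such that the solution exists on $\mc C_{T,X}$ and
\[ \|\Psi_{T,X}(\tau)-g\cdot\Psi^v\|_{H^k(\B)}\lesssim e^{-\omega\tau}\|\mb d-\mb d^*\|_*
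\qquad\text{for all }\tau\ge0. \]
\item $\mc M$ contains every equivariant element of $\mc U$, and for these $X=v=0$ and $g=1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[nongenericity]\label{thm:meagre}
The data which blow up with profile $W_0$ form a meagre subset of $\mc D(\B_2)$.
\end{theorem}

Remarks:
\begin{itemize}
\item Part (2) of Theorem~\ref{thm:stable} recovers the stability theorem of \cite{D14,CDGH16}, at higher
regularity than in \cite{D14}. Part (1) extends it to nonsymmetric data.
\item Theorem~\ref{thm:meagre} has no smallness assumption, and by scaling the radius $2$ is immaterial.
It shows that the open set of \cite{D14} has no analogue without symmetry, near $\mb d^*$ or anywhere else.
In particular, there are data arbitrarily close to $\mb d^*$ in $C^\infty$ which do not blow up with
profile $W_0$, for any choice of blowup point, Lorentz frame and gauge.
\item The genericity conjecture \emph{within} the equivariant class is not affected. What fails is its
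extension to Eq.~\eqref{eq:YM}.
\item We do not determine the exact value of $N$, nor the eventual fate of a generic perturbation of $\mb d^*$.
\end{itemize}

\subsection{An outline of the proof}
\begin{enumerate}
\item We find an ansatz which reduces Eq.~\eqref{eq:lin} to two coupled radial wave equations in $1+9$
dimensions with an explicit symmetric potential.
\item For real $\lambda>0$ the resulting mode equation is self--adjoint with respect to a weight that
depends on $\lambda$. Weights of this type appear in the work of Merle and Zaag \cite{MZ07}. The lowest
eigenvalue changes sign as $\lambda$ varies, which proves Theorem~\ref{thm:mode}.
\item In similarity coordinates the linearized flow has only finitely many nondecaying modes. As in
\cite{MRRS22,DM26b}, we take many derivatives in order to dominate a noncompact perturbation.
\item Theorem~\ref{thm:stable} follows from the Lyapunov--Perron method and an adjustment of the symmetry
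parameters. This scheme is taken from \cite{D14,DM26b}.
\item We adapt the classical invariant cone argument to gauge orbits: two solutions which stay near
the orbit of $\Psi^v$ cannot differ mainly in an unstable direction. Together with the fact that the
evolution is an open map on constrained data, this gives Theorem~\ref{thm:meagre}.
\end{enumerate}

\subsection{Notation}
Repeated indices are summed. On $\so$ we use the inner product $\frac12\operatorname{tr}(M_1^TM_2)$, and we note that
$[M,x\wedge y]=Mx\wedge y+x\wedge My$. We write $\|\cdot\|_m$ for the norm of $H^m=H^m(\B)$. The relation
$a\lesssim b$ means that $a\le Cb$ for a constant $C>0$.

\section{The first--order system in similarity coordinates}

\subsection{The Cauchy problem}\label{sec:cauchy}
In the temporal gauge we regard $F_{ij}=-F_{ji}$ as an independent unknown and obtain
\[ \partial_tA_j=E_j,\qquad \partial_tE_j=D_iF_{ij},\qquad \partial_tF_{ij}=D_iE_j-D_jE_i. \]
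With $D_j=\partial_{\xi_j}+[\sA_j,\cdot\,]$, the triple $\Psi=\Psi_{T,X}=(\sA,\sE,\sF)$ then solves
\begin{equation}\label{eq:sys}
\begin{aligned}
(\partial_\tau+\xi\cdot\nabla+1)\sA_j&=\sE_j,\\
(\partial_\tau+\xi\cdot\nabla+2)\sE_j&=D_i\sF_{ij},\\
(\partial_\tau+\xi\cdot\nabla+2)\sF_{ij}&=D_i\sE_j-D_j\sE_i
\end{aligned}
\end{equation}
on $\B$. We abbreviate this as $\partial_\tau\Psi=\mb L_0\Psi+\mb Q(\Psi,\Psi)$, where $\mb Q$ is symmetric,
bilinear and contains no derivatives.

The principal part of $\mb L_0$ is $-\xi\cdot\nabla+M_j\partial_j$ with constant matrices $M_j$. They are symmetric
with respect to $|\Psi|^2=|\sA|^2+|\sE|^2+\sum_{i<j}|\sF_{ij}|^2$, and
$\langle\xi_jM_j\Psi,\Psi\rangle=2\xi_i\langle\sF_{ij},\sE_j\rangle\le|\Psi|^2$ for $|\xi|=1$.
Integration by parts therefore gives
\begin{equation}\label{eq:energy}
(-\xi\cdot\nabla\Phi+M_j\partial_j\Phi\,|\,\Phi)_{L^2}\le\tfrac52\|\Phi\|_0^2 .
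\end{equation}
The same holds with $D_j$ in place of $\partial_j$, because $M_j[\sA_j,\cdot\,]$ is skew--symmetric.

For smooth initial values the equation $\partial_\tau\Phi=\mb L_0\Phi$ is solved by extending them to $\R^5$
and applying the Fourier transform in the coordinates $(t,x)$. By \eqref{eq:energy} and
$\nabla^m\mb L_0=(\mb L_0-m)\nabla^m$, this defines a strongly continuous semigroup on every $H^m$. Smooth
functions belong to the domain of its generator.

For $m\ge3$ the map $\mb Q$ is bounded on $H^m$. Duhamel's formula thus yields a unique local flow for
Eq.~\eqref{eq:sys}. Its domain is open in $[0,\infty)\times H^m$ and its time--$\tau$ maps are smooth.
By the Moser estimate $\|\mb Q(\Psi,\Psi)\|_m\lesssim\|\Psi\|_{L^\infty}\|\Psi\|_m$, the existence time does not
depend on $m$. Hence the flow preserves $C^\infty$ and is continuous there. In the coordinates $(t,x)$ this gives
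uniqueness and continuous dependence on truncated light cones, in either time direction.
If $\Psi(\tau)$ is a solution, then so is $g(e^{-\tau}\,\cdot)\cdot\Psi(\tau)$ for every gauge transformation $g$ on $\B$.

The constraint quantities $G_{ij}:=\sF_{ij}-\partial_i\sA_j+\partial_j\sA_i-[\sA_i,\sA_j]$ and $H:=D_j\sE_j$ satisfy
\begin{equation}\label{eq:constr}
(\partial_\tau+\xi\cdot\nabla+2)G_{ij}=0,\qquad(\partial_\tau+\xi\cdot\nabla+3)H=\tfrac12[G_{ij},\sF_{ij}].
\end{equation}
They vanish for all $\tau$ if they vanish initially. Consequently, the solution of Eq.~\eqref{eq:sys} with initial value
$\mb U(\mb d;T,X)$ is the Yang--Mills evolution of $\mb d$ in $\mc C_{T,X}$.

\subsection{The boosted profiles}\label{sec:boost}
The form $A^*$ annihilates the position vector $(t,x)$, and so does its pullback under the boost with
velocity $v$. The time component of this pullback is therefore $(-t)^{-1}a_0(\xi)$, $\xi=\frac{x}{-t}$, with
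$a_0$ smooth and $a_0(0)=0$. The equation $\xi\cdot\nabla g=ga_0$, $g(0)=1$, is a regular ODE along rays. Its
solution is smooth in $(\xi,v)$ and transforms the pullback into a self--similar solution $A^v$ in the temporal gauge.
This defines $\Psi^v$. It is a static solution of Eq.~\eqref{eq:sys} which satisfies the constraints and is
smooth in $(\xi,v)$. We shall use the following fact:
\begin{equation}\label{eq:span}
\text{the components of $\sE^v(0)$ and $\sF^v(0)$ together span }\so .
\end{equation}
Indeed, their span is that of the curvature components of $A^*$ at an interior point of $\mc C$.
At $r=0$ we have $F_{ij}=\frac{16}{5t^2}e_i\wedge e_j$. For $0<r<-t$, let $e_1,\dots,e_4$ be an orthonormal basis of
$n^\perp$. Then $F(n,e_i)=-r^{-1}W_r\,n\wedge e_i$ and $F(e_i,e_j)=r^{-2}(1-W^2)\,e_i\wedge e_j$, and both
coefficients are nonzero.

\subsection{The Gauss constraint}\label{sec:gauss}
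Let $(A,E)$ be any smooth pair on a closed ball $\Sigma$, and let $X$ be an interior point of $\Sigma$.
With $y=x-X$, solve $y\cdot\nabla g=g\,y_jA_j$, $g(X)=1$, and define $\phi$ by
\[ (g\phi g^{-1})(x)=-\int_0^1s^4\,\big(g\,(D_jE_j)\,g^{-1}\big)(X+sy)\,ds . \]
Then $D_j(y_j\phi)=5\phi+y_jD_j\phi=-D_jE_j$. Hence
\[ \Pi_X(A,E):=(A,E+y\phi) \]
belongs to $\mc D(\Sigma)$. The map $\Pi_X$ is continuous in $C^\infty$. On each ball $\B_\ell(X)\subset\Sigma$ we have
$\|\phi\|_{C^m}\le C\|D_jE_j\|_{C^m}$, where $C$ depends only on $\ell$, $m$ and a bound for $\|A\|_{C^m}$ on that ball.
In particular, $\Pi_X$ changes nothing on a ball $\B_\ell(X)$ on which the constraint already holds.

\section{Linear perturbation theory}

\subsection{A reduction of the linearized equation}\label{sec:red}
In this subsection $W=W_0(\frac r{-t})$. The indices $\mu,\nu$ refer to the $(t,r)$--plane with metric $-dt^2+dr^2$,
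and $i,j$ refer to the unit sphere $\mathbb S^4$. Put $\vartheta=n\wedge dn$, so that $A^*=(1-W)\vartheta$.
For a constant $\Omega\in\so$ we define
\[ \mathsf R=1-2nn^T,\qquad \Omega_+=\Omega,\qquad \Omega_-=\mathsf R\Omega\mathsf R,\qquad w_\pm=1\mp W . \]
We look for perturbations without angular components and, as is customary in black hole perturbation
theory, express them through scalar potentials.

\begin{lemma}\label{lem:red}
Suppose that for $0<r\le -t$ the functions $Z_\pm(t,r)$ satisfy
\begin{equation}\label{eq:Z}
\partial^\mu\Big(\frac{\partial_\mu Z_\pm}{r^2w_\pm^2}\Big)=\frac{5Z_\pm-Z_\mp}{2r^4}.
\end{equation}
Then
\begin{equation}\label{eq:B}
B=b^+\Omega_++b^-\Omega_-,\qquad b^\pm:=\frac{\partial_rZ_\pm\,dt+\partial_tZ_\pm\,dr}{r^2w_\pm^2},
\end{equation}
solves Eq.~\eqref{eq:lin} for $0<r\le-t$. Moreover, $r^4\dot F_{tr}=-Y$, where
$Y:=\frac12\sum_\pm(5Z_\pm-Z_\mp)\Omega_\pm$.
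\end{lemma}

\begin{proof}
From $\mathsf R\,d\mathsf R=2\vartheta=-d\mathsf R\,\mathsf R$ we get $d\Omega_-=-2[\vartheta,\Omega_-]$, and therefore
\[ D_i\Omega_\pm=\pm w_\pm[\vartheta_i,\Omega_\pm]. \]
In an orthonormal basis of $n^\perp$ we have $\vartheta_i=n\wedge e_i$. The operator
$M\mapsto[\vartheta^i,[\vartheta_i,M]]$ multiplies $e_i\wedge e_j$ by $-2$ and $n\wedge e_j$ by $-3$. It thus equals
$M\mapsto-\frac12(5M-\mathsf RM\mathsf R)$. Since $D^i\vartheta_i=n\wedge\Delta_{\mathbb S^4}n=0$, it follows that
\begin{equation}\label{eq:lap}
D^iD_i\Omega_\pm=-\tfrac12w_\pm^2(5\Omega_\pm-\Omega_\mp).
\end{equation}
The background satisfies $F_{tr}=0$ and $F_{\mu i}=\pm\partial_\mu w_\pm\,\vartheta_i$. The perturbation satisfies
$B_i=0$, $\dot F_{ij}=0$ and $\dot F_{i\mu}=\sum_\pm b^\pm_\mu D_i\Omega_\pm$. Eq.~\eqref{eq:Z} gives
$r^4\dot F_{tr}=r^4\sum_\pm(\partial_tb^\pm_r-\partial_rb^\pm_t)\Omega_\pm=-Y$.

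The angular components of the left--hand side of Eq.~\eqref{eq:lin} are
\[ r^{-2}\partial^\mu(r^2\dot F_{\mu i})+[B^\mu,F_{\mu i}]
=\sum_\pm\mp\frac{\partial^\mu(r^2w_\pm^2b^\pm_\mu)}{r^2w_\pm}\,[\vartheta_i,\Omega_\pm]. \]
They vanish because $\partial^\mu(r^2w_\pm^2b^\pm_\mu)=-\partial_t\partial_rZ_\pm+\partial_r\partial_tZ_\pm=0$.
The remaining components are
\[ r^{-4}\partial^\mu(r^4\dot F_{\mu\nu})+r^{-2}\sum_\pm b^\pm_\nu D^iD_i\Omega_\pm . \]
As a one--form, the first term is $r^{-4}(\partial_rY\,dt+\partial_tY\,dr)$. By \eqref{eq:lap}, the second term is its negative.
\end{proof}

Next we remove the singular coefficients from Eq.~\eqref{eq:Z}. Let $z=r^2/t^2$, $q=5+3z$ and $h=5-z$, so that
$w_+=8z/q$ and $w_-=2h/q$.

\begin{lemma}\label{lem:V}
The functions $Z_\pm=r^5w_\pm(-t)^{-3-\lambda}u_\pm(z)$ solve Eq.~\eqref{eq:Z} if $\mb u=(u_+,u_-)$ solves
\begin{equation}\label{eq:ode}
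J_\lambda\mb u+V\mb u+(\lambda+3)(\lambda+4)\mb u=0,\qquad
J_\lambda:=-4z(1-z)\partial_z^2-\big(18-(18+4\lambda)z\big)\partial_z .
\end{equation}
Here $V$ is the symmetric matrix with entries
\[ V_{++}=-\frac{40h}{q^2},\qquad V_{+-}=-\frac{8h}{q^2},\qquad
V_{--}=-\frac{25}{2}-\frac{25(1-z)^2(255+58z-9z^2)}{2h^2q^2}. \]
On $[0,1)$ we have $V_{--}<-\frac{25}2$, and $V\ge-\frac{96}5$ as a quadratic form.
\end{lemma}

\begin{proof}
Put $\Box=\partial_r^2-\partial_t^2$ and $K_\pm=rw_\pm$. For any function $y$,
\[ \partial^\mu\big(K^{-2}\partial_\mu(Ky)\big)
=\frac1K\Big(\Box y+\frac{\Box K}{K}y-2\frac{\partial^\mu K\partial_\mu K}{K^2}y\Big). \]
Eq.~\eqref{eq:W} says that $\Box(rW)=3W(W^2-1)/r$, so $\Box K_\pm/K_\pm=\pm3W(1\pm W)/r^2$. With
$Z_\pm=K_\pm r^4f_\pm$, Eq.~\eqref{eq:Z} therefore becomes $\Box\mb f+\frac8r\partial_r\mb f=t^{-2}V\mb f$, where
\[ \frac{V_{\pm\pm}}{t^2}=2\frac{\partial^\mu K_\pm\partial_\mu K_\pm}{K_\pm^2}
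+\frac{\mp3W(1\pm W)+\frac52w_\pm^2-12}{r^2},\qquad \frac{V_{+-}}{t^2}=-\frac{w_+w_-}{2r^2}. \]
This gives $V_{+-}$ as stated. Keeping the two diagonal contributions apart, we find
\begin{align*}
V_{++}&=\Big(\frac{18}z-\frac{72}q+\frac{72z-200}{q^2}\Big)+\Big(-\frac{18}z+\frac{72}q-\frac{32z}{q^2}\Big),\\
V_{--}&=\Big(\frac2z-\frac{160}{hq}+\frac{3200z(1-z)}{h^2q^2}\Big)+\Big(-\frac2z-\frac{280+200z}{q^2}\Big),
\end{align*}
and these simplify to the stated expressions. Substituting $\mb f=(-t)^{-3-\lambda}\mb u(z)$ yields Eq.~\eqref{eq:ode}.

On $[0,1)$ we have $hq\ge25$ and $0<(1-z)^2(255+58z-9z^2)\le255$. Hence $-\frac{88}5\le V_{--}<-\frac{25}2$.
The bound for $V$ follows, since $V_{++}\ge-8$ and $|V_{+-}|\le\frac85$.
\end{proof}

\subsection{Construction of the unstable modes}

\begin{proposition}\label{prop:ev}
Let $\lambda_0=\frac12(\sqrt{51}-7)$. For some $\lambda_*\in(\lambda_0,1)$, Eq.~\eqref{eq:ode} has a nonzero real
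solution which is analytic on $[0,1]$.
\end{proposition}

\begin{proof}
For $\lambda>0$ put $m_\lambda=z^{7/2}(1-z)^{\lambda-1}$. Then
$J_\lambda=-4m_\lambda^{-1}\partial_z\,z(1-z)m_\lambda\,\partial_z$ is a Jacobi operator. Its closure from the
polynomials is self--adjoint on $L^2((0,1),m_\lambda dz;\R^2)$. The Jacobi polynomials form an orthogonal eigenbasis,
and the eigenvalue in degree $j$ is $4j(j+\frac72+\lambda)$. Since $V$ is bounded, $J_\lambda+V$ is self--adjoint
on the same domain and has compact resolvent. Let $\nu(\lambda)$ be its lowest eigenvalue.

We claim that $\nu$ is continuous. Let $\nu_j(\lambda)$ be the minimum of the Rayleigh quotient over the polynomials
of degree less than $j$. This is a continuous function of $\lambda>0$, and $|\nu_j|\le C:=\sup|V|$. Split a function in the
domain as $\mb u=\mb u_1+\mb u_2$ into Jacobi degrees $<j$ and $\ge j$. Then
\[ ((J_\lambda+V)\mb u|\mb u)\ge\nu_j\|\mb u_1\|^2+(4j^2-C)\|\mb u_2\|^2-2C\|\mb u_1\|\|\mb u_2\|
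\ge\big(\nu_j-O(j^{-2})\big)\|\mb u\|^2 . \]
Since also $\nu\le\nu_j$, we get $\nu_j\to\nu$ uniformly, which proves the claim.

The constant test function $(0,1)$ and Lemma~\ref{lem:V} give
\[ -\tfrac{96}5\le\nu(\lambda)<-\tfrac{25}2\qquad\text{for all }\lambda>0 . \]
The product $(\lambda+3)(\lambda+4)$ equals $\frac{25}2$ at $\lambda_0$ and $20$ at $1$. Thus
$\nu(\lambda)+(\lambda+3)(\lambda+4)$ has a zero $\lambda_*\in(\lambda_0,1)$. A corresponding eigenfunction $\mb u$
solves Eq.~\eqref{eq:ode} on $(0,1)$.

It remains to examine the endpoints. They are regular singular points, with Frobenius indices $\{0,-\frac72\}$ at $z=0$
and $\{0,1-\lambda_*\}$ at $z=1$, the same for both components. Neither pair differs by an integer.
Near $0$ we therefore have $\mb u=\mb a_0+z^{-7/2}\mb a_1$ with analytic $\mb a_0,\mb a_1$, and $\mb a_1\equiv0$ if
$\mb a_1(0)=0$. Square integrability forces $\mb a_1(0)=0$. In the same way,
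$\mb u=\mb c_0+(1-z)^{1-\lambda_*}\mb c_1$ near $1$. Since $\mb u$ lies in the domain of $J_{\lambda_*}$, the function
$J_{\lambda_*}\mb u$ is orthogonal to the constants. Hence
\[ 0=\int_0^1\big(z^{9/2}(1-z)^{\lambda_*}\mb u'\big)'dz=-(1-\lambda_*)\mb c_1(1), \]
and so $\mb c_1\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mode}]
Define $Z_\pm$ by Lemma~\ref{lem:V} and Proposition~\ref{prop:ev}, and define $B_\Omega$ by \eqref{eq:B}.
The $Z_\pm$ are homogeneous of degree $2-\lambda_*$, so the components of $B_\Omega$ have degree $-1-\lambda_*$.

On $\mc C$, the functions $r^{-7}Z_+$ and $r^{-5}Z_-$ are smooth in $(t,r^2)$, and $r^{-2}w_+$ and $w_-$ are smooth in $(t,r^2)$
and positive. Thus $b^+$ and $r^{-2}b^-$ are combinations of $dt$ and $r\,dr$ with smooth coefficients.
Moreover, $r^2\Omega_-=r^2\Omega-2(xx^T\Omega+\Omega xx^T)$ is a polynomial. Hence $B_\Omega$ is smooth on all of $\mc C$,
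and it is a mode solution by Lemma~\ref{lem:red}.

If $B_\Omega=D\chi$, then $\dot F_{tr}=[F_{tr},\chi]=0$. On the other hand,
\[ Y=(Z_++Z_-)(\Omega_++\Omega_-)+\tfrac32(Z_+-Z_-)(\Omega_+-\Omega_-). \]
The matrices $\Omega_+\pm\Omega_-$ are orthogonal to each other, and for $\Omega\ne0$ neither vanishes identically on
$\mathbb S^4$. Since $\mb u\ne0$, we conclude that $\dot F_{tr}\not\equiv0$.
\end{proof}

There are also five neutral modes which do not come from symmetries. We need them only for the bound $N\ge15$.
From here on, Latin indices are Cartesian again.

\begin{lemma}\label{lem:neutral}
For $c\in\Lambda^4\R^5$ let $\gamma_j$ be the matrix with entries $(\gamma_j)_{ab}=c_{jabl}x_l$. There is a function
$f(t,r)\not\equiv0$ such that $B=f\gamma_j\,dx^j$ is a mode solution with $\lambda=0$ for every $c$.
\end{lemma}

\begin{proof}
Write $A^*_j=a\sigma_j$ with $\sigma_j=x\wedge e_j$ and $a=(1-W)/r^2$. Then $F_{0j}=a_t\sigma_j$ and
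\[ F_{ij}=(2a-r^2a^2)\,e_i\wedge e_j+(\tfrac1ra_r+a^2)(x_i\sigma_j-x_j\sigma_i). \]
The antisymmetry of $c$ gives $x_i\gamma_i=\partial_i\gamma_i=[\sigma_i,\gamma_i]=0$ as well as
\[ [\sigma_i,\partial_i\gamma_j]=[\gamma_i,e_i\wedge e_j]=2\gamma_j,\qquad[\sigma_i,[\sigma_i,\gamma_j]]=-2r^2\gamma_j . \]
Thus $D^\alpha B_\alpha=0$, and Eq.~\eqref{eq:lin} reads $D^\alpha D_\alpha B_\beta+2[B^\alpha,F_{\alpha\beta}]=0$.
Its time component holds trivially. Its spatial components reduce to
$f_{tt}=f_{rr}+\frac6rf_r+\frac6{r^2}(1-W^2)f$. For $f=r^{-2}\varphi(\rho)$ a factor $1-\rho^2$ cancels, and we are left with
\[ \varphi''+\frac2\rho\varphi'=\frac{150(1-\rho^2)}{\rho^2(5+3\rho^2)^2}\,\varphi . \]
This equation is regular at $\rho=1$. We take the solution with Frobenius index $2$ at $\rho=0$, which is even.
\end{proof}

\subsection{Spectral analysis of the linearized flow}
Fix $v$ and let $\mb L=\mb L_0+2\mb Q(\Psi^v,\cdot)$. As a bounded perturbation of $\mb L_0$, it generates a semigroup
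$\mb S(\tau)$ on every $H^m$. Spectra refer to the complexification. The infinitesimal gauge transformations of $\Psi^v$ are
\[ \Gamma\chi:=\big(-d\chi-[\sA^v,\chi],\ [\chi,\sE^v],\ [\chi,\sF^v]\big). \]

\begin{proposition}\label{prop:spec}
Let $k\ge k(v)$, where $k(v)\ge5$ is sufficiently large. On $H^k$, the spectrum of $\mb L$ in $\{\Re\lambda\ge-\frac12\}$ consists of finitely many
eigenvalues of finite algebraic multiplicity. Let $\mb P$ and $\mb P_+$ be the Riesz projections for
$\{\Re\lambda\ge0\}$ and $\{\Re\lambda>0\}$. Then the following hold.
\begin{enumerate}
\item There is $\omega>0$ such that, for $\tau\ge0$,
\[ \|\mb S(\tau)(1-\mb P)\|+\|\mb S(-\tau)\mb P_+\|\lesssim e^{-2\omega\tau},\qquad
\|\mb S(\tau)(1-\mb P_+)\|+\|\mb S(-\tau)\mb P\|\lesssim e^{\omega\tau/2}. \]
Here $\mb S(-\tau)$ is the inverse of $\mb S(\tau)$ on $\rg\mb P$.
\item The elements of $\rg\mb P$ are smooth and satisfy the linearized constraints.
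\item $\mb P_+\Gamma\chi=0$ for all $\chi\in H^{k+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_0$ be the supremum of the norm of the zeroth--order coefficient of $\mb L$. It does not depend on $k$.
For smooth $\Phi=\mb S(\tau)\Phi_0$, the inequality \eqref{eq:energy} gives
\[ \tfrac12\tfrac{d}{d\tau}\|\nabla^k\Phi\|_0^2\le(\tfrac52+C_0-k)\|\nabla^k\Phi\|_0^2+C_k\|\nabla^k\Phi\|_0\|\Phi\|_{k-1}. \]
Let $k\ge C_0+5$. Since $\mb S$ is a semigroup on $H^{k-1}$, Gronwall's inequality yields
\[ \|\mb S(\tau)\Phi_0\|_k\le Ce^{-\tau}\|\Phi_0\|_k+C(\tau)\|\Phi_0\|_{k-1}. \]
The embedding $H^k\subset H^{k-1}$ is compact. By Hennion's theorem \cite{H93}, such an estimate for the powers of
$\mb S(1)$ implies that its essential spectral radius is at most $e^{-1}$. The essential growth bound of $\mb S$ is thus at most $-1$.
In a closed right half--plane beyond this bound, a generator has finitely many spectral points, and their Riesz projection has finite rank.
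On the complementary subspace the growth bound is at most the maximum of the essential growth bound and the
spectral bound of the remaining spectrum. See \cite[Corollary IV.2.11 and Theorem V.3.1]{EN00}.
This proves the first assertion and (1).

The same argument applies on $H^m$ for every $m\ge k$. The resolvents on $H^m$ and $H^k$ agree, and hence so do the Riesz
projections. Thus $\mb PH^m\subset H^m$ is dense in the finite--dimensional space $\rg\mb P$, so it equals $\rg\mb P$. This proves smoothness.
Now write $\Phi\in\rg\mb P$ as $\mb S(\tau)\mb S(-\tau)\Phi$. The linearization of \eqref{eq:constr}, integrated along
characteristics, bounds the linearized quantity $\dot G$ of $\Phi$ by
$e^{-2\tau}\|\mb S(-\tau)\Phi\|_{C^1}$. This tends to zero, because $\mb S(-\tau)$ grows at most polynomially on $\rg\mb P$. So $\dot G=0$ on $\rg\mb P$.
The second equation in \eqref{eq:constr} then gives $\dot H=0$ in the same way.

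For smooth $\chi$, gauge invariance gives $\mb S(\tau)\Gamma\chi=\Gamma(\chi(e^{-\tau}\,\cdot))$, which is bounded in $\tau$.
By (1) this forces $\mb P_+\Gamma\chi=0$, and (3) follows by density.
\end{proof}

For $c=(c_0,c')\in\R\times\R^5$ we set
\[ \Theta_c:=c_0\big(\xi\cdot\nabla+\operatorname{diag}(1,2,2)\big)+c'\cdot\nabla . \]

\begin{lemma}\label{lem:eig}
For every $v$, the map $c\mapsto\Theta_c\Psi^v$ is injective from $\R^6$ to $\ker(1-\mb L)$. Moreover, there is an injective
linear map $\Omega\mapsto\Phi_\Omega$ from $\so$ to $\ker(\lambda_*-\mb L)$.
\end{lemma}

\begin{proof}
The function $e^\tau\Theta_c\Psi^v$ is the linearized solution $(c_0\partial_t+c'\cdot\nabla_x)A^v$ in similarity coordinates.
If it vanishes, then the derivative of $|E^v|^2+|F^v|^2$ in the direction $c$ vanishes on $\mc C$. This density is gauge invariant. It
extends to a nonzero real--analytic function on $\R^{1+5}\setminus\{0\}$ which tends to zero at infinity. Hence $c=0$.

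Next, apply to $B_\Omega$ the boost and the gauge transformation of Section~\ref{sec:boost}. Boosts preserve $\mc C$, so we obtain a
smooth homogeneous solution of the equation linearized at $A^v$. Write its time component as $(-t)^{-1-\lambda_*}\beta(\xi)$.
We remove this component by adding $D\chi$, where
\[ \chi=-(-t)^{-\lambda_*}\int_0^1s^{\lambda_*-1}\beta(s\xi)\,ds . \]
The result is a solution $e^{\lambda_*\tau}\Phi_\Omega$ of $\partial_\tau\Phi=\mb L\Phi$. If $\Phi_\Omega=0$, then $B_\Omega$
is pure gauge, and so $\Omega=0$.
\end{proof}

The group $O(5)$ acts on connections by $A\mapsto R\,((R^{-1})^*A)\,R^{-1}$, and correspondingly on triples. The equivariant
fields are those fixed by $SO(5)$. This action fixes $\Psi^0$ and commutes with Eq.~\eqref{eq:sys}.

\begin{lemma}\label{lem:sym}
Let $v=0$, and let $\mc S\subset\rg\mb P$ be spanned by the $\Theta_c\Psi^0$, the $\partial_{v_j}\Psi^v|_{v=0}$, and the $\Gamma\chi$ with
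constant $\chi$. Then $\dim\mc S=21$ and $\dim\rg\mb P\ge36$. The equivariant elements of $\rg\mb P$ are the multiples of $\Theta_{(1,0)}\Psi^0$.
\end{lemma}

\begin{proof}
Boosts, constant gauge transformations and Lemma~\ref{lem:neutral} give $O(5)$--equivariant linear maps from $\R^5$,
$\Lambda^2\R^5$ and $\Lambda^4\R^5$ to $\ker\mb L$. The last two maps are clearly nonzero. If the first were zero, then
$F^{\alpha\beta}F_{\alpha\beta}$ would be Lorentz invariant on $\mc C$, hence a multiple of $(t^2-r^2)^{-2}$. But this function is smooth
up to $r=-t$ and nonzero at $r=0$. The three representations are irreducible and pairwise inequivalent, so their images form
a direct sum of dimension $5+10+5$. With Lemma~\ref{lem:eig} we get $\dim\mc S=6+5+10$ and $\dim\rg\mb P\ge21+5+10$.

By Proposition~\ref{prop:spec}(2), each equivariant $\Phi\in\rg\mb P$ generates a smooth equivariant solution
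$-\phi(\tau,\rho)\,n\wedge dn$ of Eq.~\eqref{eq:lin}, and $\phi$ determines $\Phi$. By the theorem of \cite{CDGH16}, the only equivariant
eigenvectors in $\rg\mb P$ are thus the multiples of $\Theta_{(1,0)}\Psi^0$. It remains to exclude a Jordan block, as was done in \cite{D14}.
Such a block would give a smooth solution $\phi=e^\tau(\tau u_1+u)$, that is,
\[ -\rho^{-2}\big(\rho^2(1-\rho^2)u'\big)'+\big(2+\tfrac3{\rho^2}(3W_0^2-1)\big)u=-(2\rho u_1'+3u_1). \]
Multiplying by $\rho^2u_1$ and integrating by parts, we would get $0=\int_0^1(\rho^3u_1^2)'d\rho=u_1(1)^2$. However, $u_1(1)=-\frac54$.
\end{proof}

\section{Nonlinear perturbation theory}

\subsection{The stable manifold via the Lyapunov--Perron method}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We use $\mb L$, $\mb S$ and $\mb P$ for the profile $\Psi^0$, with $k\ge k(0)$.
The map $(A,E)\mapsto D_jE_j$ is smooth from $H^{k+2}\times H^{k+1}(\B_2)$ to $H^k(\B_2)$. Its derivative at $\mb d^*$ is onto,
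because the Dirichlet problem for $D_jD_j$ is uniquely solvable. Hence $\mc D^k$ is a Hilbert manifold near $\mb d^*$.

For $\theta=(v,g)\in\R^5\times SO(5)$ near $\theta_0=(0,1)$ put $\Psi^\theta=g\cdot\Psi^v$. Then $\Psi^\theta+\Phi$ solves Eq.~\eqref{eq:sys} if and only if
\[ \partial_\tau\Phi=\mb L\Phi+\mb N_\theta(\Phi),\qquad\mb N_\theta(\Phi):=2\mb Q(\Psi^\theta-\Psi^0,\Phi)+\mb Q(\Phi,\Phi). \]
For $\mb w\in\ker\mb P$ consider the equation
\[ \Phi(\tau)=\mb S(\tau)\mb w+\int_0^\tau\mb S(\tau-s)(1-\mb P)\mb N_\theta(\Phi(s))\,ds
-\int_\tau^\infty\mb S(\tau-s)\mb P\mb N_\theta(\Phi(s))\,ds \]
in the space of continuous $H^k$--valued functions with norm $\sup_{\tau\ge0}e^{\omega\tau}\|\Phi(\tau)\|_k$.
By Proposition~\ref{prop:spec}(1), the right--hand side is a smooth function of $(\theta,\mb w,\Phi)$. Its derivative in $\Phi$
vanishes at $(\theta_0,0,0)$. The implicit function theorem gives a locally unique solution, which depends smoothly on $(\theta,\mb w)$ and vanishes
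for $\mb w=0$. In particular, $\|\Phi(\tau)\|_k\lesssim e^{-\omega\tau}\|\mb w\|_k$. This $\Phi$ solves the evolution equation
with initial value $\mb w+\mb h(\theta,\mb w)$, where $\mb h:=\mb P\Phi(0)$. The map $\mb h$ and its derivative vanish at $(\theta_0,0)$.

Now let $p=(T,X,\theta)$ and define
\[ \mb F(\mb d,p):=\mb P\mb z-\mb h\big(\theta,(1-\mb P)\mb z\big)\in\rg\mb P,\qquad\mb z:=\mb U(\mb d;T,X)-\Psi^\theta . \]
If $\mb F(\mb d,p)=0$, then $\Psi_{T,X}=\Psi^\theta+\Phi$ with $\mb w=(1-\mb P)\mb z$. The triple $(A,E,F)$ lies in $H^{k+1}(\B_2)$,
so $\mb U$ is $C^1$ with values in $H^k$. Hence $\mb F$ is $C^1$ near $(\mb d^*,p_0)$, where $p_0=(1,0,\theta_0)$, and $\mb F(\mb d^*,p_0)=0$.

At this point, $\partial_p\mb F$ is an isomorphism onto $\mc S$ by Lemma~\ref{lem:sym}. We claim that $\partial_{\mb d}\mb F$ maps the tangent space of $\mc D^k$
onto $\rg\mb P$. Given $\Phi\in\rg\mb P$, extend its first two components smoothly to a pair $\mb e$ on $\B_2$. By
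Proposition~\ref{prop:spec}(2) and Section~\ref{sec:gauss}, the smooth curve $\mb d_s=\Pi_0(\mb d^*+s\mb e)$ satisfies
$\mb U(\mb d_s;1,0)=\Psi^0+s\Phi+O(s^2)$. This proves the claim.

Split $\rg\mb P=\mc S\oplus\mc S'$ and let $N=\dim\mc S'$. By Lemma~\ref{lem:sym}, $N\ge15$. The $\mc S$--component of $\mb F(\mb d,p)$
vanishes for a locally unique $p=p(\mb d)$, which is a $C^1$ function of $\mb d$. The map $\mb d\mapsto\mb F(\mb d,p(\mb d))\in\mc S'$ is then a submersion at $\mb d^*$.
Its zero set $\mc M$ in a small neighborhood $\mc U$ has property (1).

Finally, let $\mb d$ be equivariant. By uniqueness, $\mb h(\theta_0,\cdot)$ commutes with $SO(5)$. Thus $\mb F(\mb d,(T,0,\theta_0))$ is equivariant,
and by Lemma~\ref{lem:sym} it is a multiple of $\Theta_{(1,0)}\Psi^0=\partial_T\mb F(\mb d^*,p_0)$. For $\mb d$ near $\mb d^*$ it therefore vanishes at some $T$
near $1$. Local uniqueness gives $p(\mb d)=(T,0,\theta_0)$, and (2) follows.
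\end{proof}

\subsection{Solutions that stay near the gauge orbit}
In this subsection we fix $v$ and $k=k(v)$. Constants may depend on $v$. All triples and gauge transformations are smooth on $\B$.

\begin{lemma}\label{lem:gauge}
If $\|\Psi-\Psi^v\|_k\le\eta$ and $\|g\cdot\Psi-\Psi^v\|_k\le\eta$ with $\eta\le1$, then $\|g-1\|_{k+1}\lesssim\eta$.
\end{lemma}

\begin{proof}
Evaluating the last two components at $\xi=0$ and using \eqref{eq:span}, we get $\operatorname{Ad}g(0)=1+O(\eta)$. Since $SO(5)$ is compact
with trivial center, $\operatorname{Ad}$ is an embedding. Thus $g(0)=1+O(\eta)$.
With $\sA'=g\cdot\sA$ we have $dg=g\sA-\sA'g$, that is,
\[ d(g-1)=[g-1,\sA^v]+g(\sA-\sA^v)-(\sA'-\sA^v)g . \]
Gronwall's inequality along rays gives $\|g-1\|_{L^\infty}\lesssim\eta$. The same identity gives
$\|g-1\|_{m+1}\lesssim\|g-1\|_m+\eta$ for $0\le m\le k$.
\end{proof}

We call a triple \emph{$\delta$--trapped} if its evolution $\Psi(\tau)$ under Eq.~\eqref{eq:sys} is global and
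$\inf_g\|g\cdot\Psi(\tau)-\Psi^v\|_k<\delta$ for all $\tau\ge0$. This property is gauge invariant.

\begin{proposition}\label{prop:cone}
There is $\delta=\delta(v)>0$ with the following property. Let $\Psi_1,\Psi_2$ be $\delta$--trapped with $\|\Psi_i-\Psi^v\|_k<\delta$. Then
\[ \|\mb P_+(\Psi_2-\Psi_1)\|_k\le\|(1-\mb P_+)(\Psi_2-\Psi_1)\|_k . \]
\end{proposition}

\begin{proof}
We omit the index $k$. By Proposition~\ref{prop:spec}(1) we can fix $\tau_0$ so large that $\kappa:=e^{\omega\tau_0}\ge2$ and
\[ \|\mb S(\tau_0)\Phi\|\ge2\kappa\|\Phi\|\quad\text{on }\rg\mb P_+,\qquad
\|\mb S(\tau_0)\Phi\|\le\tfrac\kappa2\|\Phi\|\quad\text{on }\ker\mb P_+ . \]
Let $\mb T$ be the time--$\tau_0$ map of Eq.~\eqref{eq:sys}. It is smooth near its fixed point $\Psi^v$, with derivative $\mb S(\tau_0)$.
Let $\eta>0$ be small, put $\delta=\eta^2$, and suppose that the conclusion fails.

We construct pairs $(\Xi_j,\Xi_j+\Delta_j)$, starting with $(\Psi_1,\Psi_2)$ for $j=0$. Each pair is gauge equivalent to
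$(\mb T^j\Psi_1,\mb T^j\Psi_2)$ and satisfies
\begin{equation}\label{eq:cone}
\|\Xi_j-\Psi^v\|<\delta,\qquad\|(1-\mb P_+)\Delta_j\|\le\|\mb P_+\Delta_j\|\neq0 .
\end{equation}
Suppose that $\|\Delta_j\|\le\eta$, as is the case for $j=0$. Since $\Psi_1$ is trapped, there is a $g$ such that
$\Xi_{j+1}:=g\cdot\mb T\Xi_j$ is within $\delta$ of $\Psi^v$. Lemma~\ref{lem:gauge} gives $\|g-1\|_{k+1}\lesssim\delta$.
We apply the same $g$ to $\mb T(\Xi_j+\Delta_j)$. The difference is then merely conjugated by $g$, so
\[ \Delta_{j+1}=g\big(\mb T(\Xi_j+\Delta_j)-\mb T\Xi_j\big)g^{-1}=\mb S(\tau_0)\Delta_j+O(\eta\|\Delta_j\|). \]
Since $\|\Delta_j\|\le2\|\mb P_+\Delta_j\|$, for small $\eta$ this implies
\[ \|(1-\mb P_+)\Delta_{j+1}\|\le\kappa\|\mb P_+\Delta_j\|\le\|\mb P_+\Delta_{j+1}\| . \]
So \eqref{eq:cone} persists and $\|\mb P_+\Delta_j\|$ at least doubles in each step. We therefore reach an index $j$ with $\eta<\|\Delta_j\|\lesssim\eta$.

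Since $\Psi_2$ is trapped, some $g\cdot(\Xi_j+\Delta_j)$ is within $\delta$ of $\Psi^v$. By Lemma~\ref{lem:gauge},
$\|g-1\|_{k+1}\lesssim\eta$. As $g$ is orthogonal, $g=1+\chi+O(\eta^2)$ in $H^{k+1}$ with $\chi=\frac12(g-g^T)$. Consequently,
\[ g\cdot(\Xi_j+\Delta_j)=\Psi^v+\Delta_j+\Gamma\chi+O(\eta^2). \]
Proposition~\ref{prop:spec}(3) now gives $\|\mb P_+\Delta_j\|\lesssim\eta^2$, whereas \eqref{eq:cone} gives $\|\mb P_+\Delta_j\|>\eta/2$.
This is a contradiction for small $\eta$.
\end{proof}

Definition~\ref{def:blow} asks only for uniform convergence. The next lemma improves this to convergence of all derivatives.

\begin{lemma}\label{lem:smooth}
In the situation of Definition~\ref{def:blow}, $\inf_g\|g\cdot\Psi_{T,X}(\tau)-\Psi^v\|_{C^m}\to0$ as $\tau\to\infty$, for every $m$.
\end{lemma}

\begin{proof}
Write $\Psi_{T,X}=\Psi=(\sA,\mathsf K)$ with $\mathsf K=(\sE,\sF)$. Since $|\mathsf K|$ is gauge invariant, it is bounded uniformly in $\tau$.
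Integrating the first equation of \eqref{eq:sys} along characteristics shows that $|\sA|$ is bounded as well.

Let $m\ge3$. The $m$--th covariant derivative $D^m\mathsf K$ satisfies the equation for $\mathsf K$ with $2$ replaced by $2+m$, up to a sum of
brackets of $D^i\mathsf K$ with $D^{m-1-i}\mathsf K$. These brackets, as well as $D^m\mathsf K-\nabla^m\mathsf K$, are sums of products of components of $\Psi$
which carry at most $m-1$ derivatives in total. By Moser's inequality they are $O(\|\Psi\|_{m-1})$ in $L^2$. Thus \eqref{eq:energy} gives
\begin{align*}
\tfrac{d}{d\tau}\|D^m\mathsf K\|_0&\le(\tfrac12-m)\|D^m\mathsf K\|_0+C\|\Psi\|_{m-1},\\
\tfrac{d}{d\tau}\|\nabla^{m-1}\sA\|_0&\le(\tfrac52-m)\|\nabla^{m-1}\sA\|_0+\|\nabla^{m-1}\mathsf K\|_0 .
\end{align*}
Put $y_j=\sup_{\tau\le\tau_1}\|\mathsf K(\tau)\|_j$. The second inequality shows that $\sup_{\tau\le\tau_1}\|\Psi\|_{m-1}\lesssim1+y_{m-1}$. The first inequality and
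interpolation then give $y_m\lesssim1+y_{m-1}\lesssim1+y_m^{1-1/m}$, with constants independent of $\tau_1$. Hence $\Psi(\tau)$ is bounded in every $H^m$.

Every sequence $\tau_j\to\infty$ now has a subsequence along which $\Psi(\tau_j)\to\Psi_\infty$ in $C^\infty$. By the identity
$dg=g\sA-(g\cdot\sA)g$, the $g_{\tau_j}$ are equicontinuous, so we may assume that they converge uniformly to some $g$.
The limit satisfies $dg=g\sA_\infty-\sA^vg$. It is therefore smooth, and $g\cdot\Psi_\infty=\Psi^v$. Thus $g\cdot\Psi(\tau_j)\to\Psi^v$ in $C^\infty$.
\end{proof}

\subsection{Nongenericity for data of arbitrary size}
We first treat a time slice on which the solution is already close to the profile.

\begin{lemma}\label{lem:nd}
For every $v$ and all sufficiently small $\varepsilon>0$ the following holds, with $k=k(v)$ and $\delta=\delta(v)$.
Let $\Sigma\subset\R^5$ and $\mc P\subset(0,\infty)\times\R^5$ be compact balls with $\B_\ell(X)\subset\Sigma$ for all $(\ell,X)\in\mc P$.
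Let $\mc N(v,\Sigma,\mc P)$ be the set of $\mb d\in\mc D(\Sigma)$ such that
\begin{enumerate}
\item[(a)] $\max_{(\ell,X)\in\mc P}\|\mb U(g\cdot\mb d;\ell,X)-\Psi^v\|_{C^{k+1}}<\varepsilon$ for some smooth $g:\Sigma\to SO(5)$,
\item[(b)] $\mb U(\mb d;\ell,X)$ is $\delta$--trapped for some $(\ell,X)\in\mc P$.
\end{enumerate}
Then $\mc N(v,\Sigma,\mc P)$ is nowhere dense in $\mc D(\Sigma)$.
\end{lemma}

\begin{proof}
We take $\varepsilon$ so small that $\|\Phi\|_{C^{k+1}}<\varepsilon$ implies $\|\Phi\|_k<\delta$.
It suffices to show that each $\mb d\in\mc N$ is a limit of interior points of the complement of $\mc N$.
After a gauge transformation, a translation and a scaling, we may assume that (a) holds with $g=1$ and (b) holds with $(\ell,X)=(1,0)$.

Fix $\Omega\ne0$. Extend the first two components of $\Phi_\Omega$ smoothly to a pair $\mb e$ on $\Sigma$, and put $\mb d_s=\Pi_0(\mb d+s\mb e)$.
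Then $\mb d_s\to\mb d$ in $\mc D(\Sigma)$ as $s\to0$. In particular, (a) holds for $\mb d_s$ with $g=1$ when $s$ is small.
The triple $\Phi_\Omega$ satisfies the constraints linearized at $\Psi^v$. Hence $\mb d+s\mb e$ violates the Gauss constraint only by
$O(\varepsilon|s|+s^2)$ in $C^k(\B)$, and Section~\ref{sec:gauss} gives
\[ \mb U(\mb d_s;1,0)-\mb U(\mb d;1,0)=s\Phi_\Omega+O(\varepsilon|s|+s^2). \]
Here and below, errors are measured in $C^k(\B)$ and the constants depend only on $v$ and $\Omega$.

The derivative of $\mb U(\mb d_s;\ell,X)$ with respect to $(\ell,X)$ in a direction $c$ is $\ell^{-1}\Theta_c\mb U(\mb d_s;\ell,X)$.
We integrate along the segment from $(1,0)$ to a point $(\ell,X)\in\mc P$ and use (a). This yields
\[ \Delta:=\mb U(\mb d_s;\ell,X)-\mb U(\mb d;1,0)=s\Phi_\Omega+\Theta_c\Psi^v+O\big(\varepsilon(|s|+|c|)+s^2\big), \]
where $c$ is a positive multiple of $(\ell-1,X)$. By Lemma~\ref{lem:eig} and $0<\lambda_*<1$, the main term lies in $\rg\mb P_+$ and has norm
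$\gtrsim|s|+|c|$. For small $\varepsilon$ and $s$ we conclude that
\[ \|\mb P_+\Delta\|_k-\|(1-\mb P_+)\Delta\|_k\gtrsim|s|\qquad\text{for all }(\ell,X)\in\mc P . \]
Let $s\ne0$ and replace $\mb d_s$ by any $\mb d'$ in a sufficiently small neighborhood of $\mb d_s$. Then the left--hand side stays positive on $\mc P$,
and (a) still holds with $g=1$. By Proposition~\ref{prop:cone}, no $\mb U(\mb d';\ell,X)$ with $(\ell,X)\in\mc P$ is $\delta$--trapped. Thus $\mb d'\notin\mc N$.
\end{proof}

For each $v$ we fix such an $\varepsilon=\varepsilon(v)$. It remains to transport the conclusion back to $t=0$.

\begin{lemma}\label{lem:open}
Let $t_1>0$ and $\Sigma=\B_{R}(X_1)$, with $|X_1|+R+t_1<2$. Put $R(t)=R+t_1-t$. Let $\mc O(t_1,\Sigma)$ be the set of $\mb d\in\mc D(\B_2)$
whose evolution is smooth on $\{0\le t\le t_1,\ |x-X_1|\le R(t)\}$. Then $\mc O(t_1,\Sigma)$ is open, and each of these solutions
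extends smoothly to a slightly larger $R$. The map
\[ \mc R_{t_1,\Sigma}:\mc O(t_1,\Sigma)\to\mc D(\Sigma),\qquad\mb d\mapsto\mb d(t_1)|_\Sigma, \]
is continuous and open.
\end{lemma}

\begin{proof}
Since $\mb U(\mb d;T,X_1)$ is continuous in $(\mb d,T)$, all assertions except the openness of $\mc R=\mc R_{t_1,\Sigma}$ follow from Section~\ref{sec:cauchy}.
Fix $\mb d\in\mc O(t_1,\Sigma)$. We construct a continuous right inverse of $\mc R$ near $\mc R\mb d$ which maps $\mc R\mb d$ to $\mb d$. This implies that $\mc R$ is open.

Choose $\sigma>0$ such that $t_1/\sigma$ is an integer and $\mb d(t)$ is smooth for $|x-X_1|\le R(t)+2\sigma$, $0\le t\le t_1$.
Let $\sigma\le t\le t_1$, and let $\mb d'\in\mc D(\B_{R(t)}(X_1))$ be close to $\mb d(t)$. Extend $\mb d'-\mb d(t)$ to $\B_{R(t)+2\sigma}(X_1)$ by a continuous
linear extension operator for smooth functions \cite{S64}, add $\mb d(t)$, and apply $\Pi_{X_1}$. We obtain data on the larger ball which extend $\mb d'$ and
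are close to $\mb d(t)$. By continuous dependence they can be evolved backwards for the time $\sigma$.

This produces data at time $t-\sigma$ on the ball of radius $R(t)+\sigma=R(t-\sigma)$. They depend continuously on $\mb d'$, and they equal $\mb d(t-\sigma)$ if $\mb d'=\mb d(t)$.
By uniqueness, their forward evolution reproduces $\mb d'$. After $t_1/\sigma$ such steps we reach $t=0$. A last extension of the same kind gives data on $\B_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meagre}]
The open sets $\{v':\|\Psi^{v'}-\Psi^v\|_{C^{k(v)+1}}<\varepsilon(v)/2\}$ cover the ball of velocities. Choose a countable subcover, indexed by $v\in\mc V$.
Consider the sets
\[ \mc R_{t_1,\Sigma}^{-1}\big(\mc N(v,\Sigma,\mc P)\big), \]
where $v\in\mc V$, $t_1$ is rational, and $\Sigma$ and $\mc P$ have rational centers and radii. There are countably many of them. The preimage of a nowhere dense
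set under a continuous open map is nowhere dense. So by Lemmas~\ref{lem:nd} and \ref{lem:open}, each of these sets is nowhere dense in $\mc D(\B_2)$.

Suppose that $\mb d$ blows up with profile $W_0$, at the point $(T,X)$ and with velocity $v'$. Choose $v\in\mc V$ whose set in the cover contains $v'$.
By Lemma~\ref{lem:smooth} there is a rational $t_1\in(0,T)$ such that, for every $t\in[t_1,T)$, some gauge transform of $\mb U(\mb d(t);T-t,X)$ is within
$\varepsilon(v)$ of $\Psi^v$ in $C^{k(v)+1}$. In particular, $\mb U(\mb d(t_1);T-t_1,X)$ is $\delta(v)$--trapped.

Choose a rational ball $\Sigma$ which contains $\B_{T-t_1}(X)$ in its interior. We take it so close to that ball that $\mb d\in\mc O(t_1,\Sigma)$ and the gauge
transformation used at time $t_1$ extends smoothly to $\Sigma$. For a sufficiently small rational ball $\mc P$ containing $(T-t_1,X)$, the data $\mb d(t_1)|_\Sigma$ then satisfy (a) and (b) of
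Lemma~\ref{lem:nd}. Hence $\mb d$ belongs to one of the countably many nowhere dense sets above.
\end{proof}

\end{document}
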